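# Friedman's ergosphere instability without unique continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman predicted that scalar waves are unstable on stationary asymptotically flat spacetimes with an ergoregion and no horizon. Moschidis proved this, with logarithmic lower bounds on the growth, assuming unique continuation across the ergosurface. We remove that assumption whenever the outer ergosurface is regular and timelike at a single point. We also show that the energy grows at least like $t^{1/d}$ along a sequence of times. For axisymmetric spacetimes we prove that exponentially growing modes exist, and we count them. The proofs build on the two-point local energy method of Metcalfe, Sterbenz and Tataru.

## 1. Introduction

### Setting

Let $\Sigma$ be a connected manifold of dimension $d\ge2$, without boundary, which outside a compact set is the exterior of a ball in $\mathbb R^d$. Let $r$ be a smooth function equal to $|x|$ there. On $M=\mathbb R\times\Sigma$ consider a smooth metric with $t$-independent coefficients,
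$$g=\mathsf n^2\big(-dt^2+\gamma_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)\big).$$
We assume $g-g_{\rm Mink}=O(r^{-\delta})$ and $\partial g=O(r^{-1-\delta})$ for some $\delta\in(0,1]$.

The Killing field $T=\partial_t$ satisfies $g(T,T)=\mathsf n^2(|\beta|_\gamma^2-1)$. We assume that the *ergoregion* $\{|\beta|_\gamma>1\}$ is nonempty. Put $\mathcal K=\{|\beta|_\gamma\ge1\}$ and let $\Omega$ be the unbounded component of $\Sigma\setminus\mathcal K$. Its boundary is the *outer ergosurface*. We write $\partial u=(u_t,du)$, with $du$ the spatial differential.

### Previous results

Friedman [F] argued heuristically that, in the absence of a horizon, some solutions of $\Box_gu=0$ have unbounded energy. The best general theorem I know is due to Moschidis [M]: for each $C$ there is a solution with $C_c^\infty$ data such that
$$\limsup_{t\to\infty}\,(\log t)^{-C}\|\partial u(t)\|_{L^2}^2=\infty .$$
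He assumes that solutions vanishing on $\mathbb R\times\Omega$ also vanish near some point of the ergosurface, and he verifies this under analyticity or axisymmetry. He writes that it "would be natural to expect that this condition can be completely removed". The condition is still assumed in the recent work [MO].

Exponentially growing modes have been computed in particular models by WKB and numerical methods [CS, ZCM, S]. I know of no general existence theorem for them.

### New results

Consider two alternative hypotheses.

**(H1)** At some point of $\partial\Omega$, the gradient of $g(T,T)$ is nonzero and spacelike. Equivalently, $\nabla_TT$ is not a multiple of $T$ there.

**(H2)** There is an open set $\mathcal U$ meeting the ergoregion such that every $L^2_{\rm loc}$ solution on $M$ that vanishes on $\mathbb R\times\Omega$ also vanishes on $\mathbb R\times\mathcal U$.

(H1) concerns only the first derivatives of $g$ at one point. (H2) is Moschidis's condition, stated for $L^2_{\rm loc}$ rather than $H^1_{\rm loc}$ solutions.

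**Theorem 1.** *Assume (H1) or (H2). Let $D$ be a bounded smooth open neighbourhood of $\mathcal K$. For every integer $s\ge1$ there is a solution of $\Box_gu=0$ with $C_c^\infty$ data such that*
$$\limsup_{t\to+\infty}\ t^{-(2s-1)/d}\,\|\partial u(t)\|^2_{H^{s-1}(D)}>0 .$$

**Corollary.** *Suppose that $\Sigma$ is simply connected and $0$ is a regular value of $g(T,T)$. Suppose there is no horizon, meaning that every point is joined to the asymptotic region by both future and past timelike curves. Then the conclusion of Theorem 1 holds.*

Indeed, if (H1) failed, each component $S$ of $\partial\Omega$ would give a null hypersurface $\mathbb R\times S$. It separates $M$, and future timelike curves cross it in only one direction, so there would be a horizon.

For the second theorem, let $\mathbb R/2\pi\mathbb Z$ act on $\Sigma$ with generator $\Phi$, preserving $\mathsf n,\gamma,\beta$. Assume that the action is free on $\mathcal K$, and that $\operatorname{span}(T,\Phi)$ contains a timelike vector at every point. Put
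$$a=\gamma^{-1}-\beta\otimes\beta,\qquad W=\min\{a(\xi,\xi):\xi(\Phi)=1\}\quad\text{near }\mathcal K .$$
The restriction of $a$ to covectors annihilating $\Phi$ defines a Riemannian metric $\hat a$ on the orbit space near $\mathcal K$. The function $W$ is negative exactly in the ergoregion.

Let $\mathcal H_m$ be the subspace of $\dot H^1\times L^2$ on which $\Phi=im$. Let $\kappa_m$ be the negative index of the conserved energy on $\mathcal H_m$. Let $\nu_m$ be the number of modes $e^{\sigma t}v(x)$ with data in $\mathcal H_m$ and $\operatorname{Re}\sigma>0$, counted with algebraic multiplicity.

**Theorem 2.** *In this axisymmetric setting let $d\ge3$. Then $\nu_m\le\kappa_m<\infty$ and*
$$\lim_{|m|\to\infty}\frac{\nu_m}{|m|^{d-1}}=\frac{\operatorname{vol}(B^{d-1})}{(2\pi)^{d-1}}\int_{\{W<0\}}|W|^{\frac{d-1}2}\,d\mathrm{vol}_{\hat a}>0 .$$
*There is $c>0$ such that all $C_c^\infty$ data outside a hyperplane give solutions with $\|\partial u(t)\|_{L^2}\gtrsim e^{ct}$ for $t\ge0$. If moreover $\beta=\varpi\Phi$ for a smooth function $\varpi$ that does not change sign, then $\nu_m=\kappa_m$ for every $m$.*

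**What is not proved.** Theorem 1 leaves open the case in which (H2) fails and every orbit of $T$ on the outer ergosurface is an unparametrised null geodesic. I do not know whether the exponent $1/d$ is optimal. The variants in [M] with several ends or with boundaries are not treated.

### Method

The key idea of Metcalfe, Sterbenz and Tataru [MST] is to bound local quantities by the energies at *both* ends of a time interval. Such a bound does not require the conserved energy to be positive, and conservation is brought in only afterwards. They assume nontrapping and that $T$ is everywhere timelike. We prove a version for suitable far-away observables which needs neither assumption (§4).

Section 3 shows that a distant source can create a wave of negative energy. Firing this source $n$ times, the two-point bound forces a certain determinant to be exponentially large in $n$. Weyl's law shows that this is impossible unless Sobolev norms grow (§§5–6). The last step is in the spirit of Guarneri's bound in quantum dynamics [G]. Theorem 2 uses the Pontryagin space method of [MST, §9], with an additional argument replacing their assumption at zero frequency.

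## 2. Preliminaries

Inner products and adjoints refer to $d\mu=\mathsf n^{d-1}d\mathrm{vol}_\gamma$. Then
$$P:=-\mathsf n^2\Box_g=\partial_t^2-2B\partial_t+L,\qquad 2B=\beta-\beta^*,\qquad \langle Lu,v\rangle=\int a(du,d\bar v)\,d\mu .$$
The energy form $E(u,v)=\langle u_t,v_t\rangle+\int a(du,d\bar v)\,d\mu$ satisfies
$$\tfrac d{dt}E(u,v)=\langle u_t,Pv\rangle+\langle Pu,v_t\rangle. \tag{1}$$
Write $E(u)=E(u,u)$. Its density is nonnegative off $\mathcal K$, and comparable to $|\partial u|^2$ outside any neighbourhood of $\mathcal K$.

Let $G$ be the forward solution operator of $P$. For $f\in C_c^\infty(M)$, the energy of $Gf$ at late times is
$$Q(f)=2\operatorname{Re}\int\langle\partial_tGf,f\rangle\,dt .$$

Fix a smooth even function $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use two standard facts on $\mathbb R\times\Omega$, where $L$ is elliptic.

**(R)** Suppose $Pv$ is smooth and all $t$-derivatives of $v$ are locally in $L^2$. Elliptic estimates applied inductively to $Lv=Pv-v_{tt}+2Bv_t$ give interior bounds for all derivatives of $v$. The estimates hold at fixed $t$, so they preserve weights in $t$.

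**(U)** An $L^2_{\rm loc}$ solution of $Pv=0$ that vanishes on $\mathbb R\times O$, with $O\subset\Omega$ open and nonempty, vanishes on $\mathbb R\times\Omega$. For smooth $v$ this is Tataru's theorem [T] for time-independent coefficients with $\partial_t$ timelike. In general, mollify in $t$ and use (R).

## 3. A distant source can create negative energy

**Proposition 3.** *Assume (H1) or (H2). Let $N\in\mathbb N$ and let $O\subset\Omega$ be open and nonempty. There is $f\in C_c^\infty(\mathbb R\times O)$ with $Q(f)<0$ whose Fourier transform in $t$ vanishes to order $N$ at $0$.*

*Proof.* Steps 1 and 2 produce $f_0\in C_c^\infty$ with $Q(\partial_t^Nf_0)<0$. It is supported in $\mathbb R\times\Omega$ under (H1), and in $\mathbb R\times\mathcal U$ under (H2).

**Step 1: the case (H1).** Let $V=|\beta|_\gamma^2-1$. Choose coordinates $(x,y)\in\mathbb R\times\mathbb R^{d-1}$ centred at the given point, such that at the origin
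$$\gamma=\mathrm{Id},\qquad \beta=\partial_x,\qquad dV=\kappa\,dy_1+\kappa'dx .$$
(H1) says that we can take $\kappa>0$. We have $a(0)=\operatorname{diag}(0,1,\dots,1)$ and $\det a=-V\det\gamma^{-1}$, so
$$a^{xx}=-\kappa y_1-\kappa'x+O(|(x,y)|^2).$$
Near the origin, $\{V<0\}$ is connected and hence lies in $\Omega$.

Substitute $(t,x,y)\to(\epsilon t,\epsilon^3x,\epsilon^2y)$, a scaling of Penrose-limit type [Pe]. On $|(x,y)|\le2\epsilon^{-1/2}$, Taylor's theorem gives
$$\epsilon^4P=\sum_{j=0}^J\epsilon^jP_j+\epsilon^{J+1}P_{J,\epsilon},\qquad P_0=-2\partial_t\partial_x+\kappa y_1\partial_x^2-\Delta_y .$$
The $P_j$ have polynomial coefficients. Those of $P_{J,\epsilon}$ are polynomially bounded, uniformly in $\epsilon$.

After Fourier transformation in $x$, the operator $P_0$ becomes
$$-2ik\partial_t+H_k,\qquad H_k=-\Delta_y-\kappa k^2y_1 .$$
After a further Fourier transformation in $y$, the group $e^{-itH_k/2k}$ is a translation followed by multiplication by a polynomial phase, smoothly in $t$ and $k>0$. So $P_0$ has a forward inverse on the class $\mathcal C$ of functions that are smooth in $t$ with Schwartz values, vanish for $t\ll0$, and have $x$-frequencies in $[\frac12,2]$. Each $P_j$ preserves $\mathcal C$.

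Take $\phi=\phi_1(y_1)\phi_2(y_2,\dots,y_{d-1})\in C_c^\infty$, nonzero, with $\phi_1\ge0$ supported in $(-2,-1)$. The operator $-\partial_{y_1}^2-\kappa y_1$ is diagonalised by the functions $\operatorname{Ai}(-\kappa^{1/3}y_1-\kappa^{-2/3}\lambda)$. These are positive when $y_1,\lambda<0$, so the spectral density of $\phi_1$ is positive on all of $(-\infty,0)$. Let $\pi_k$ be the spectral measure of $\phi$ for $H_k$. Since $\pi_1$ is the convolution of that density with a nonzero positive measure, it charges $(-\infty,0)$.

The forward solution of $(-2ik\partial_t+H_k)v=\theta(t)\phi$ satisfies, at late times,
$$\langle H_kv,v\rangle=\frac1{4k^2}\int\lambda\,|\hat\theta(-\lambda/2k)|^2\,d\pi_k(\lambda).$$
At $k=1$ the right side is negative for some $\hat\theta\in C_c^\infty(0,\infty)$. By approximation, it is negative for some $\theta=\theta_1^{(N)}$ with $\theta_1\in C_c^\infty$. It remains negative for $k$ near $1$.

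Let $f_*=\theta(t)\alpha(x)\phi(y)$, where $\hat\alpha\ne0$ is smooth and supported sufficiently close to $1$. By Plancherel, $v_0=P_0^{-1}f_*$ satisfies
$$e_0:=\int|\nabla_yv_0|^2-\kappa y_1|\partial_xv_0|^2\,dx\,dy<0$$
at a time $t_1$ after the support of $\theta$.

Solve $P_0v_j=-\sum_{i=1}^jP_iv_{j-i}$ in $\mathcal C$. Put
$$\zeta_\epsilon=\zeta(\epsilon^{1/2}|(x,y)|),\qquad \tilde v=\zeta_\epsilon\sum_{j\le J}\epsilon^jv_j,\qquad f_\epsilon=\epsilon^{-4}\zeta_\epsilon f_* .$$
On the support of $f_\epsilon$ we have $V=\epsilon^2(\kappa y_1+O(\epsilon^{1/2}))<0$. Thus $f_\epsilon=\partial_t^Nf_0$ with $f_0\in C_c^\infty(\mathbb R\times\Omega)$.

Return to the original variables. Up to time $\epsilon t_1$ we have $P\tilde v-f_\epsilon=O(\epsilon^{J-3})$ in $L^2$. The local-in-time energy estimate gives $\|\partial(Gf_\epsilon-\tilde v)\|=O(\epsilon^{J-3})$, while $\|\partial\tilde v\|=O(\epsilon^{-3})$. The Taylor expansion of $a$ gives, at time $\epsilon t_1$,
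$$E(\tilde v)=\mathsf n(0)^{d-1}\epsilon^{2d-3}\big(e_0+O(\epsilon)\big).$$
Taking $J=2d+4$ and $\epsilon$ small yields $Q(f_\epsilon)<0$.

**Step 2: the case (H2).** Near a point of $\mathcal U$ in the ergoregion, choose a constant covector $\xi$ with $\omega(x):=\beta\cdot\xi-|\xi|_\gamma>0$. Let $u$ be the solution with data $(1,i\lambda\omega)\phi e^{i\lambda x\cdot\xi}$, where $\phi$ is a bump function near that point. By induction using the equation,
$$\partial_t^ju(0)=\lambda^j\big((i\omega)^j\phi+O_{C^\infty}(\lambda^{-1})\big)e^{i\lambda x\cdot\xi}.$$
Since $\omega^2+a(\xi,\xi)=-2\omega|\xi|_\gamma<0$, we get $E(\partial_t^Nu)<0$ for large $\lambda$. Take $f_0=P(\theta u)$, where $\theta(t)$ rises from $0$ to $1$ in a short interval around $t=0$.

**Step 3: moving the source.** Let $\Delta_hf=f(\cdot+h)-f$ be the difference in time. For small $h>0$ we have $Q(\Delta_h^Nf_0)<0$.

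Let $[f]\in H^1\times L^2$ be the data at $t=0$ of the homogeneous solution that equals $Gf$ at late times. Then $Q(\Delta_h^Nf)$ is a continuous function of $[f]$. It suffices to approximate $[f_0]$ by $[f_1]$ with $f_1\in C_c^\infty(\mathbb R\times O)$, and then take $f=\Delta_h^Nf_1$.

Let $\ell$ be a continuous functional annihilating all such $[f_1]$. By the energy estimate, $\ell[f]=\iint vf\,d\mu\,dt$ for some $v\in L^2_{\rm loc}(M)$. Since $[P\phi]=0$ for test functions $\phi$, we have $Pv=0$. Also $v=0$ on $\mathbb R\times O$. By (U), $v$ vanishes on $\mathbb R\times\Omega$, and under (H2) also on $\mathbb R\times\mathcal U$. Hence $\ell[f_0]=0$, and Hahn–Banach finishes the proof. ∎

## 4. An exterior two-point estimate

The next lemma is a version of the Carleman estimate with bounded weight in [MST, §5], with an added weight in time. The multiplier argument is related to those of [CV, D].

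Fix $N\ge0$. For $\lambda\ge1$ and $R\ge4R_0$, define $\varphi(r)$ and $\vartheta(t,r)$ by
$$\varphi'=\lambda r^{-1/4}\zeta(r/R),\qquad \varphi(3R_0)=0,\qquad e^{\vartheta}=\langle t/r^2\rangle^{-N}.$$
For functions on $\mathbb R\times\{r>R_0\}$ put
$$\|h\|_{\mathcal Y}=\|rh\|_{L^2(r\le2R)}+\sum_{\rho=2R,4R,8R,\dots}(R\rho)^{1/2}\|h\|_{L^2(\rho\le r\le2\rho)} .$$

**Lemma 4.** *Let $R_0$ be sufficiently large, depending only on $g$ and $N$. Let $I\subset\mathbb R\setminus\{0\}$ be compact, $\lambda\ge1$, and $R$ sufficiently large depending on $\lambda$ and $I$. Suppose $u$ is smooth, Schwartz in $t$, has time frequencies in $I$, and has compact spatial support in $\{r>R_0\}$. Then*
$$\|e^{\varphi+\vartheta}u\|_{L^2(r\le4R_0)}\le C\|e^{\varphi+\vartheta}Pu\|_{\mathcal Y},$$
*with $C$ independent of $\lambda$, $R$ and $I$.*

*Proof.* We integrate against $dx\,dt$. With $\mathsf g=\mathsf n^2g^{-1}$ we have $P=-\partial_\mu\mathsf g^{\mu\nu}\partial_\nu+O(r^{-1-\delta})\partial$. Put $v=e^{\varphi+\vartheta}u$, $h=e^{\varphi+\vartheta}Pu$, and
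$$Y=\mathsf g^{\mu\nu}(\partial_\mu r)\partial_\nu+\frac{d-1}{2r},\qquad \varsigma=\mathsf g(dr,dr)=1+O(r^{-\delta}).$$
We have $0\le\vartheta_r\le2N/r$ and $|\vartheta_t|+|\partial^2\vartheta|\le Cr^{-2}$. Therefore
$$h=-\partial_\mu(\mathsf g^{\mu\nu}\partial_\nu v)-\varsigma\varphi'^2v+2(\varphi'+\vartheta_r)Yv+O\big(r^{-1-\delta}|\partial v|+\mathsf e|v|\big), \tag{2}$$
where $\mathsf e=r^{-2}+\varphi'/r+|\varphi''|$.

Fix $\rho\ge2R$. Define a Lipschitz weight by $w=r$ for $r\le2R$, and
$$rw'/w=\max\{(2R/r)^{\delta/2},\mathbf 1_{[\rho,2\rho]}\}\quad\text{for }r>2R .$$
Then $r^{-1-\delta/2}w\le w'\le w/r$. Also $w\le CR$, and $w'\ge R/\rho$ on $[\rho,2\rho]$.

Multiply (2) by $2w\overline{Yv}$, take real parts and integrate by parts. For the Minkowski metric, the first term of (2) contributes the integral of
$$w'\Big(|v_t|^2+\big|v_r+\tfrac{d-1}{2r}v\big|^2\Big)+\Big(\frac{2w}r-w'\Big)\Big(|\nabla_{\rm ang}v|^2+\tfrac{(d-1)(d-3)}{4r^2}|v|^2\Big).$$
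The integration by parts differentiates $\mathsf g$ and $w$ at most once. So passing to the true metric costs $O(wr^{-1-\delta})(|\partial v|^2+r^{-2}|v|^2)$. The second term of (2) contributes $\big(\varsigma^2(w\varphi'^2)'+O(r^{-1-\delta})w\varphi'^2\big)|v|^2$. Dropping $4w\vartheta_r|Yv|^2\ge0$, we obtain
$$2\int w|h||Yv|\ge\int\tfrac12w'|\partial v|^2+\varsigma^2(w\varphi'^2)'|v|^2+4w\varphi'|Yv|^2-C\,\mathrm{Err}, \tag{3}$$
$$\mathrm{Err}=wr^{-1-\delta}\big(|\partial v|^2+\varphi'^2|v|^2\big)+wr^{-3}|v|^2+w\,\mathsf e\,|v||Yv| .$$

*The region $r\le R$.* Here $w=r$, $(w\varphi'^2)'=\frac12\varphi'^2$ and $r\varphi'\ge R_0^{3/4}$. Moreover
$$Cw\,\mathsf e\,|v||Yv|\le4r\varphi'|Yv|^2+C'r^{-1}\varphi'|v|^2 .$$
So for $R_0$ large, independently of $\lambda$, the integrand on the right of (3) is at least $\frac14(|\partial v|^2+r^{-2}|v|^2)$.

*The region $r\ge R$.* Here $\varphi'+r|\varphi''|$ is at most $C\lambda R^{-1/4}$ and vanishes for $r>2R$. So the integrand is at least
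$$\tfrac12w'|\partial v|^2-o(1)\,w'\big(|\partial v|^2+|v|^2\big)\qquad(R\to\infty).$$
Since $0\notin I$, the function $u$ is the time convolution of $u_t$ with a fixed Schwartz function. Also $e^{\vartheta(t,r)}\le C\langle t-t'\rangle^Ne^{\vartheta(t',r)}$. Hence, at each spatial point,
$$\|v\|_{L^2_t}\le C_I\big(\|v_t\|_{L^2_t}+r^{-2}\|v\|_{L^2_t}\big).$$
For large $R$ this absorbs the $|v|^2$ terms.

Writing $|Dv|^2=|\partial v|^2+r^{-2}|v|^2$, we have shown $\int w'|Dv|^2\le C\int w|h||Dv|$. Let
$$\mathsf M^2=\int_{r\le2R}|Dv|^2+\sup_{\rho\ge2R}\frac R\rho\int_{\rho\le r\le2\rho}|Dv|^2 .$$
Taking the supremum over $\rho$ gives $\mathsf M^2\le C\|h\|_{\mathcal Y}\mathsf M$, which proves the lemma. ∎

Let $\mathcal S=\{R_0\le r\le4R_0\}$ and fix $k\in\mathbb N$. For smooth $F$ supported in $\mathbb R\times\mathcal S$ put
$$\|F\|_X=\|\langle t\rangle^NF\|_{L^2_tH^k_x}.$$

**Proposition 5.** *Let $f\in C_c^\infty(\mathbb R\times\{3R_0<r<4R_0\})$ and $\eta>0$. Let $\Psi=\psi(D_t)$ with $\psi\in C_c^\infty(\mathbb R\setminus\{0\})$ real. There is a smooth $z$, supported in $\{r>R_0\}$, such that:*

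*(a) $F=Pz$ is supported in $\mathbb R\times\mathcal S$, has time frequencies in $\operatorname{supp}\psi$, and $\|F-\Psi f\|_X\le\eta$;*

*(b) $\sup_t\|\partial z(t)\|_{L^2}<\infty$ and $\langle t\rangle^Nz_t\in L^2(\mathbb R\times\mathcal S)$.*

This is a two-point estimate in dual form. By (1), it implies that finite-energy solutions of $Pu=0$ obey
$$\Big|\int_{t_1}^{t_2}\langle u_t,F\rangle\,dt\Big|\le C\big(\|\partial u(t_1)\|_{L^2(r>R_0)}+\|\partial u(t_2)\|_{L^2(r>R_0)}\big).$$

*Proof.* Let $\phi\in C_c^\infty(\mathbb R\times\{r>R_0\})$. Since $\varphi\ge0$ on the support of $f$, Lemma 4 applied to $\Psi\phi$ gives
$$|\langle\phi,\Psi f\rangle_{L^2(M)}|\le C_f\|e^{\varphi+\vartheta}\Psi P\phi\|_{\mathcal Y}.$$
By Hahn–Banach there is $y$ with $\|y\|_{\mathcal Y^*}\le C_f$ such that $z_1=\Psi(e^{\varphi+\vartheta}y)$ solves $Pz_1=\Psi f$ in $\{r>R_0\}$.

The weight $\varphi+\vartheta$ is bounded above, and $\varphi\le-c\lambda$ for $r\le2R_0$. On $\mathcal S$ we have $e^\vartheta\le C\langle t\rangle^{-N}$. Each $\partial_t^j\Psi$ is convolution with a Schwartz function. So for every $j$ we have $\langle t\rangle^N\partial_t^jz_1\in L^2(\mathbb R\times\mathcal S)$, and
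$$\|\langle t\rangle^N\partial_t^jz_1\|_{L^2(r<2R_0)}\le C_je^{-c\lambda},\qquad \sup_\rho\frac1\rho\iint_{r<\rho}|\partial_t^jz_1|^2<\infty, \tag{4}$$
with $C_j$ independent of $\lambda$.

Let $\chi_1(r)$ vanish for $r\le\frac43R_0$ and equal $1$ for $r\ge\frac53R_0$. Put $z=\chi_1z_1$. By (R) and (4), $z$ is smooth and $F-\Psi f=[P,\chi_1]z_1$ has $X$-norm $O(e^{-c\lambda})$. This gives (a) for large $\lambda$.

It remains to bound the energy. The second bound in (4) and Caccioppoli's inequality for $Lz=F-z_{tt}+2Bz_t$ give $\iint_{r<5\rho}|\partial z|^2\le C\rho$. So there is $t_\rho\in[0,\rho]$ with $\|\partial z(t_\rho)\|_{L^2(r<5\rho)}\le C$. On the support of $z$, the energy density is comparable to $|\partial z|^2$ and the energy flux is at most twice the density. The energy inequality in a cone therefore gives, for $|t|<\rho$,
$$\|\partial z(t)\|_{L^2(r<\rho)}\le C+C\|F\|_{L^1L^2}.$$
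Let $\rho\to\infty$. ∎

## 5. Two determinant bounds

The first lemma is a finite-dimensional substitute for Jensen's inequality.

**Lemma 6.** *For each $C_0>0$ there is $c_0>0$ with the following property. Let $A,K,\Gamma$ be $n\times n$ matrices with $K,\Gamma\ge0$ and $\operatorname{tr}\Gamma\le C_0n$. Suppose all eigenvalues of $A$ have real part at most $-1$, and*
$$2\operatorname{Re}\langle Ap,p+q\rangle+\langle(1+K)p,p\rangle+\langle\Gamma q,q\rangle\ge0\qquad(p,q\in\mathbb C^n). \tag{5}$$
*Then $\log\det(1+K)\ge c_0n$.*

*Proof.* Let $0<\varepsilon\le1$, and put $\Theta=\max(1,\varepsilon\Gamma)$ in the sense of functional calculus. Taking $q=-\varepsilon\Theta^{-1}Ap$ in (5) and using $\Gamma\le\Theta/\varepsilon$ gives
$$\varepsilon A^*\Theta^{-1}A\le A+A^*+1+K .$$
Set
$$H=\Theta+\varepsilon(1+K),\qquad M_1=\Theta^{1/2}-\varepsilon\Theta^{-1/2}A,\qquad M_2=\Theta^{1/2}-\Theta^{-1/2}.$$
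Then $M_1^*M_1\le H$, $M_2^*M_2\le H$, and $M_1-M_2=\Theta^{-1/2}(1-\varepsilon A)$.

Let $\gamma_i$ be the eigenvalues of $\Gamma$. The rank of $M_2$ is $n'=\#\{i:\varepsilon\gamma_i>1\}$. So $(M_1-M_2)H^{-1/2}$ has norm at most $2$, and at most $n'$ singular values exceeding $1$. Hence
$$(1+\varepsilon)^n\le|\det(1-\varepsilon A)|\le2^{n'}(\det\Theta)^{1/2}(\det H)^{1/2}.$$
Since $\Theta\ge1$, we have $\det H\le(1+\varepsilon)^n\det\Theta\,\det(1+K)$. Therefore
$$\frac{n\varepsilon}4\le\frac n2\log(1+\varepsilon)\le\sum_{\varepsilon\gamma_i>1}\log(2\varepsilon\gamma_i)+\frac12\log\det(1+K).$$
Integrate against $\varepsilon^{-2}d\varepsilon$ over $[\varepsilon_0,1]$, using $\int_{1/\gamma}^\infty\log(2\varepsilon\gamma)\varepsilon^{-2}d\varepsilon\le2\gamma$. This gives
$$\frac n4\log\frac1{\varepsilon_0}\le2C_0n+\frac1{2\varepsilon_0}\log\det(1+K).$$
Choose $\varepsilon_0=e^{-8C_0-4}$. ∎

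**Lemma 7.** *Let $\Lambda>0$ be an operator on a Hilbert space $\mathcal H$, with orthonormal eigenbasis $e_i$ and eigenvalues $\lambda_i$. Suppose $\#\{\lambda_i\le\lambda\}\le C\lambda^\theta$ for all $\lambda>0$, where $\theta>0$. Then for every linear $J:\mathbb C^n\to\mathcal H$ and $\lambda>0$,*
$$\log\det(1+J^*\Lambda^{-1}J)\le\lambda^{-1}\|J\|_{HS}^2+C\theta^{-1}\lambda^\theta .$$

*Proof.* The determinant equals $\det(1+\Lambda^{-1/2}JJ^*\Lambda^{-1/2})$. By Hadamard's inequality this is at most $\prod_i(1+x_i/\lambda_i)$, where $x_i=|J^*e_i|^2$. Now sum the inequalities $\log(1+x_i/\lambda_i)\le x_i/\lambda+\log^+(\lambda/\lambda_i)$. ∎

## 6. Proof of Theorem 1

Put $b=(2s-1)/(2d)$ and
$$|u(t)|_s=\|\partial u(t)\|_{L^2(\Sigma)}+\|\partial u(t)\|_{H^{s-1}(D)}.$$
Suppose the theorem fails. Since $\|\partial u\|^2\le C(|E(u)|+\|\partial u\|_{L^2(D)}^2)$, every solution with $C_c^\infty$ data then satisfies
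$$|u(t)|_s=o(t^b)\qquad(t\to+\infty). \tag{6}$$
Fix an integer $N\ge b+3$. Then fix $R_0$ as in §4, with $\overline D\subset\{r<R_0\}$.

**Step 1: a priori bounds.** Let $S(t)\phi$ be the solution with data $(0,\phi)$. Apply Banach–Steinhaus on the Fréchet space of smooth $\phi$ supported in $\mathcal S$. By (6) there is $k$ with
$$|S(t)\phi|_s\le C\langle t\rangle^b\|\phi\|_{H^k}\qquad(t\ge0).$$
Use this $k$ in the norm of $X$. For $\|F\|_X<\infty$ define $GF(t)=\int_{-\infty}^tS(t-t')F(t')\,dt'$. Since $\int\langle t\rangle^{b+2}\|F(t)\|_{H^k}dt\le C\|F\|_X$, we have
$$|GF(t)|_s\le C\|F\|_X\begin{cases}\langle t\rangle^b,&t\ge0,\\ \langle t\rangle^{-2},&t\le0.\end{cases} \tag{7}$$
In particular $Q$ is defined and continuous in the norm of $X$. By (6) and dominated convergence, $|GF(t)|_s=o(t^b)$ as $t\to+\infty$.

**Step 2: the source.** Take $f$ from Proposition 3 with $O=\{3R_0<r<4R_0\}$. Let $\psi(\omega)=\zeta(\epsilon\omega)-\zeta(\omega/\epsilon)$. Because $\hat f$ vanishes to order $N$ at $0$, we have $\Psi f\to f$ in $X$ as $\epsilon\to0$. Proposition 5 therefore gives $z$ and $F=Pz$ with $Q(F)<0$. Normalise so that $Q(F)=-4$, and put $u=GF$.

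The time frequencies of $F$ lie in a compact set avoiding $0$. So there is a Schwartz function $\alpha$ with $F=\alpha'*F$. Hence $u=\alpha*u_t$ and $\partial u_t=\alpha''*\partial u$. On $D$ we have $Lu=2Bu_t-u_{tt}$. It follows that
$$\|u(t)\|_{H^s(D)}+\|Lu(t)\|_{H^{s-1}(D)}=o(t^b). \tag{8}$$

**Step 3: repeating the source.** Fix a large $\tau$, independent of $n$. For $1\le j\le n$, let $u_j,z_j,F_j$ be $u,z,F$ delayed by $j\tau$. For $p,q\in\mathbb C^n$ put $U=\sum p_ju_j$ and $Z=\sum q_jz_j$. Let $t_*=(n+1)\tau$, and define
$$\tilde A_{lj}=\int_{-\infty}^{t_*}\langle\partial_tu_j,F_l\rangle\,dt,\qquad A''_{lj}=\int_{-\infty}^{t_*}\langle F_j,\partial_tz_l\rangle\,dt .$$
Integrate (1) for the pairs $(U,U)$ and $(U,Z)$. The terms at $t=-\infty$ vanish by (7) and Proposition 5(b). Thus
$$E(U+Z)(t_*)=2\operatorname{Re}\langle\tilde Ap,p+q\rangle+2\operatorname{Re}\langle A''p,q\rangle+\langle\Gamma_0q,q\rangle, \tag{9}$$
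where $\langle\Gamma_0q,q\rangle=E(Z)(t_*)$.

Since $z$ is supported in $\{r>R_0\}$ and has bounded energy, $\Gamma_0\ge0$ and $\operatorname{tr}\Gamma_0\le Cn$. The weighted bounds on $F$ and $z_t$ give $|A''_{lj}|\le C\langle j-l\rangle^{-N}$, so $\|A''\|\le C$.

Write $\tilde A=A+A'$, where $A'$ contains the entries with $j>l$. By (7), $\|\partial u(t-t')\|\le Ct'^{-2}\langle t\rangle^{b+2}$ for $t'\ge1$. Hence $|A'_{lj}|\le C((j-l)\tau)^{-2}$. Also $2\operatorname{Re}A_{jj}\to Q(F)=-4$ as $\tau\to\infty$, uniformly in $j$ and $n$.

Choose $\tau$ so that $\|A'\|\le\frac14$ and $\operatorname{Re}A_{jj}\le-1$. Since $A$ is triangular, all its eigenvalues have real part at most $-1$.

**Step 4: a lower bound for the energy.** Take $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal K$. The energy density is nonnegative where $\chi\ne1$, and $Z=0$ on $D$. So at time $t_*$,
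$$E(U+Z)\ge\int\chi^2a(dU,d\bar U)\,d\mu=\big\langle\chi LU-2a(dU,d\chi),\,\chi U\big\rangle .$$
Let $\Lambda_0=(1+d^*d)^{1/2}$ on $D$ with Dirichlet conditions. Let $\Lambda=\Lambda_0^{2s-1}$, acting on $L^2(D)^2$. Define
$$Jp=\Big(\Lambda_0^{s-1}\big(\chi LU-2a(dU,d\chi)\big),\ \Lambda_0^s(\chi U)\Big)\Big|_{t=t_*},\qquad K=J^*\Lambda^{-1}J .$$
By Cauchy–Schwarz,
$$E(U+Z)(t_*)\ge-\langle Kp,p\rangle. \tag{10}$$
The functions to which $\Lambda_0$ is applied are supported in $\operatorname{supp}\chi$. So (8) gives $\|J\|_{HS}^2=o(n^{1+2b})$.

**Step 5: contradiction.** We have
$$2|\langle A'p,p\rangle|+2|\langle(A'+A'')p,q\rangle|\le|p|^2+C|q|^2 .$$
So (9) and (10) imply (5) with $\Gamma=\Gamma_0+C$. Lemma 6 gives $\log\det(1+K)\ge c_0n$, with $c_0$ independent of $n$.

On the other hand, Weyl's law shows that Lemma 7 applies with $\theta=d/(2s-1)=1/(2b)$. Taking $\lambda=(\epsilon n)^{2b}$ gives
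$$\log\det(1+K)\le o(n)+C\epsilon n$$
for every $\epsilon>0$. This is a contradiction. ∎

## 7. Proof of Theorem 2

We use three classical results.

* **Pontryagin's theorem** [Po; B]. A skew-adjoint operator on a Pontryagin space of negative index $\kappa$ has a $\kappa$-dimensional nonpositive invariant subspace in its domain, on which its spectrum lies in $\{\operatorname{Re}\sigma\ge0\}$. The same holds with $\{\operatorname{Re}\sigma\le0\}$.
* **Elliptic unique continuation** [A]. Consider a second-order elliptic equation with smooth coefficients and real principal part on a connected manifold. A solution that vanishes on an open set vanishes identically.
* **The semiclassical Weyl law** for magnetic Schrödinger operators, in the form (12) below.

**Step 1: the index.** Choose an invariant bounded smooth neighbourhood $D$ of $\mathcal K$ such that the action is free on $\overline D$. Choose an invariant $\chi\in C_c^\infty(D)$ equal to $1$ near $\mathcal K$.

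A nonzero spatial covector with $\xi(\Phi)=0$ annihilates a timelike vector, so $a(\xi,\xi)=\mathsf n^2g^{-1}(\xi,\xi)>0$. By compactness, $a+C_0\chi^2\Phi\otimes\Phi\ge c\gamma^{-1}$ for some $C_0,c>0$. Hence for $\mathbf u=(u_0,u_1)\in\mathcal H_m$,
$$E(\mathbf u)+C_0m^2\|\chi u_0\|^2\ge c\|\mathbf u\|^2. \tag{11}$$
On functions with $\Phi=im$, the operator $L$ agrees with the elliptic operator $L-C_0\chi^2(\Phi^2+m^2)$.

Since $d\ge3$, the map $u_0\mapsto\chi u_0$ is compact from $\dot H^1$ to $L^2$. So $\kappa_m<\infty$, and
$$\mathcal Z=\ker E=\{(u_0,0)\in\mathcal H_m:Lu_0=0\}$$
is finite-dimensional. The quotient $\mathcal H_m/\mathcal Z$ is a Pontryagin space of index $\kappa_m$.

In a local trivialisation of $D\to D/S^1$, write $u=e^{im\theta}\tilde u$. Completing the square gives
$$a(du,d\bar u)=|(d+im\mathbf A)\tilde u|_{\hat a}^2+m^2W|\tilde u|^2,$$
with a smooth connection form $\mathbf A$. This is a magnetic Schrödinger form with semiclassical parameter $1/|m|$. With either Dirichlet or Neumann conditions on $D$, its number of eigenvalues below $\lambda m^2$ is
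$$\Big(\frac{\operatorname{vol}(B^{d-1})}{(2\pi)^{d-1}}\int_{D/S^1}(\lambda-W)_+^{\frac{d-1}2}d\mathrm{vol}_{\hat a}+o(1)\Big)|m|^{d-1}. \tag{12}$$
This is the usual Dirichlet–Neumann bracketing formula; on a small cell, a change of gauge makes $\mathbf A$ small.

Since $a\ge0$ off $D$, the index $\kappa_m$ lies between the Dirichlet and Neumann counts at $\lambda=0$. So $\kappa_m$ has the asymptotics claimed for $\nu_m$.

**Step 2: an invariant subspace.** The wave group on $\mathcal H_m$ has generator
$$\mathcal A(u_0,u_1)=(u_1,\,2Bu_1-Lu_0),\qquad \ker\mathcal A=\mathcal Z .$$
It induces an $E$-unitary group on $\mathcal H_m/\mathcal Z$, whose generator is therefore skew-adjoint.

Generalised eigenvectors with $\operatorname{Re}\sigma>0$ give solutions tending to $0$ as $t\to-\infty$. So $E$ vanishes on their span, which meets $\mathcal Z$ trivially. Hence $\nu_m\le\kappa_m$.

Let $\mathcal N\subset\mathcal H_m$ be the preimage of the subspace given by Pontryagin's theorem. It is invariant under the group and has dimension $\kappa_m+\dim\mathcal Z$. On it $E\le0$, and the spectrum of $\mathcal A$ lies in $\{\operatorname{Re}\sigma\ge0\}$.

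**Step 3: there are no eigenvalues $i\omega$ with $\omega\in\mathbb R\setminus\{0\}$.** An eigenvector has the form $(v,i\omega v)$, where $v\in H^1$ and
$$P_\omega v:=(L-2i\omega B-\omega^2)v=0 .$$
By Step 1 this is an elliptic equation, so $v$ is smooth.

Apply Lemma 4 with $N=0$ to $\alpha(\epsilon t)e^{i\omega t}v'(x)$, where $\hat\alpha\in C_c^\infty$ and $v'\in C_c^\infty(r>R_0)$. Dividing by $\|\alpha(\epsilon\,\cdot)\|_{L^2}$ and letting $\epsilon\to0$ gives the same estimate for $P_\omega$, in spatial norms.

Take $v'=\chi_1\zeta(r/\rho)v$, with $\chi_1$ as in §4. The commutator with the outer cutoff contributes $O_\lambda(\rho^{-1/2})$, which disappears as $\rho\to\infty$. The commutator with $\chi_1$ contributes $O(e^{-c\lambda})$. Letting $\lambda\to\infty$ gives $v=0$ on $\{3R_0<r<4R_0\}$. By unique continuation, $v=0$.

Let $\mathcal N_0$ be the generalised kernel of $\mathcal A|_{\mathcal N}$. We have shown
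$$\nu_m\ge\kappa_m-\dim(\mathcal N_0/\mathcal Z). \tag{13}$$

**Step 4: the generalised kernel is small.** Use the equivalent norm $\|\mathbf u\|_*^2=\|u_1-\beta u_0\|^2+\|du_0\|^2$. The standard energy estimate gives
$$|\operatorname{Re}\langle\mathcal A\mathbf u,\mathbf u\rangle_*|\le C_1\|\mathbf u\|_*^2,$$
with $C_1$ independent of $m$. The restriction $\mathcal A_0=\mathcal A|_{\mathcal N_0}$ is nilpotent, hence strictly triangular in some orthonormal basis. Therefore
$$\|\mathcal A_0\|_{HS}^2=\tfrac12\|\mathcal A_0+\mathcal A_0^*\|_{HS}^2\le2C_1^2\dim\mathcal N_0 .$$
So $\|\mathcal A\mathbf u\|_*\le2C_1\|\mathbf u\|_*$ on a subspace of $\mathcal N_0$ of at least half its dimension.

On this subspace $\|du_1\|+\|Lu_0\|\le C\|\mathbf u\|$. Also $E\le0$, so (11) gives $\|\mathbf u\|\le C|m|\|\chi u_0\|$. Thus $\mathbf u\mapsto\chi u_0$ is injective there, and
$$\|L(\chi u_0)\|\le C|m|\,\|\chi u_0\|,$$
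with $C$ independent of $m$.

The Dirichlet operator of Step 1 therefore has at least $\frac12\dim\mathcal N_0$ eigenvalues in $[-C|m|,C|m|]$. The coefficient in (12) is continuous in $\lambda$, so $\dim\mathcal N_0=o(|m|^{d-1})$. Together with (13), this proves the asymptotic formula for $\nu_m$.

**Step 5: exponential growth.** Repeat Steps 2–4 with the half-plane $\{\operatorname{Re}\sigma\le0\}$. For large $|m|$ this gives an eigenvector $\mathbf w$ with eigenvalue $-\sigma$, where $\operatorname{Re}\sigma>0$. Since $\mathbf w\notin\mathcal Z$, the functional $E(\cdot,\mathbf w)$ is nonzero on the dense set of $C_c^\infty$ data. By conservation of $E$,
$$|E(e^{t\mathcal A}\mathbf u,\mathbf w)|=e^{t\operatorname{Re}\sigma}|E(\mathbf u,\mathbf w)| .$$
This gives exponential growth whenever $E(\mathbf u,\mathbf w)\ne0$.

**Step 6: the exact count.** Suppose $\beta=\varpi\Phi$, so that $B=im\varpi$ when $\Phi=im$. By (11), $\kappa_0=0$, so we may take $m\ne0$.

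If $\mathcal N_0\ne\mathcal Z$, there is $\mathbf u$ with $0\ne\mathcal A\mathbf u\in\mathcal Z$. This means that $0\ne u_1\in H^1$, $Lu_1=0$ and $Lu_0=2Bu_1$. Pairing the last equation with $u_1$ gives $\int\varpi|u_1|^2d\mu=0$.

The function $\varpi$ does not change sign and is nonzero in the ergoregion, so $u_1$ vanishes on an open set. Unique continuation gives $u_1=0$, a contradiction. Hence $\mathcal N_0=\mathcal Z$, and (13) gives $\nu_m=\kappa_m$. ∎
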